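\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\E{\mathbb E}\def\P{\mathbb P}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cN{\mathcal N}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bfe{\mathbf e}
\DeclareMathOperator{\dist}{dist}

\title{Isomorphism and disjointness of von Neumann flows\\ over all irrational rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for two von Neumann flows with one singularity to be disjoint, with no assumption on the rotation numbers. Two such flows are either disjoint or isomorphic. They are isomorphic exactly when their jumps agree up to a prescribed sign and two explicit series converge. This completes a theorem of Dong and Kanigowski, which covers jumps of different absolute values. It follows that for $C^r$ roofs the $GL_2(\Z)$-class of the rotation number is an invariant precisely when $q_{n+1}=O(q_n^{\max(r,2)})$. Over every Liouville rotation, smooth time changes fail to be joining rigid, and the flows cannot be classified by countable structures.
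\end{abstract}

\tableofcontents

\section{Introduction}

We determine all joinings between two von Neumann flows with one singularity. These flows go back to \cite{vN}. They appear on the ergodic component of singular velocity changes of locally Hamiltonian flows on $\T^2$ (see \cite{FL2,DK}), and they are represented as special flows over an irrational rotation under a roof
\[
f(x)=A_f\{x\}+f_{ac}(x),\qquad A_f\neq0,\quad f_{ac}\in C^1(\T),\quad \inf f>0 .
\]
The flow is \emph{of class $C^r$} if $f_{ac}\in C^r(\T)$, and \emph{linear} if $f_{ac}$ is constant. Throughout, $(T_t)$ is such a flow over $\alpha$ under $f$, and $(S_t)$ is one over $\beta$ under $g$. Dong and Kanigowski \cite{DK} proved that they are disjoint if $|A_f|\ne|A_g|$.

Let $\alpha=[0;a_1,a_2,\dots]$ have denominators $q_0=1$, $q_1=a_1$, $q_{n+1}=a_{n+1}q_n+q_{n-1}$. Put $\bar f=\int_\T f$ and
\[
t_{n,b}=\sum_{i=1}^{bq_n}f(i\alpha),\qquad P_n=\{t_{n,b}:0\le b\le a_{n+1}\}.
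\]
Thus $P_n$ lists the times at which the outgoing separatrix completes its successive turns of $q_n$ crossings. Primes denote the same objects for $(\beta,g)$. For finite sets $P,P'\subset\R$ let
\[
\Delta(P,P')=\min_{c\in\R}\ \frac1{|P|}\sum_{t\in P}\min\{1,\dist(t+c,P')\}^2 .
\]
We prove the following.

\begin{theorem}\label{main}
For all irrational $\alpha,\beta$, the flows $(T_t)$ and $(S_t)$ are either disjoint or isomorphic. They are isomorphic if and only if there is $k\in\Z$ such that
\[
\text{\rm(i) } A_g=(-1)^kA_f,\qquad
\text{\rm(ii) } \sum_{n>|k|}|q_n\bar f-q'_{n+k}\bar g|<\infty,\qquad
\text{\rm(iii) } \sum_{n>|k|}\Delta(P_n,P'_{n+k})<\infty .
\]
Every ergodic joining other than the product is the graph of an isomorphism, and any two isomorphisms differ by a time shift.
\end{theorem}

Condition (i) contains the theorem of \cite{DK}. In two situations the criterion becomes purely arithmetic.

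\begin{corollary}\label{c1}
Assume that $f_{ac},g_{ac}$ are trigonometric polynomials and $\alpha,\beta$ are arbitrary, or that both flows are of class $C^r$ and $q_{n+1}=O(q_n^r)$. If for some $k$
\[
A_g=(-1)^kA_f,\qquad a'_{n+k}=a_n\ \text{ for all large }n,\qquad q'_{n+k}\bar g/(q_n\bar f)\to1,
\]
then the flows are isomorphic. Otherwise they are disjoint.
\end{corollary}

Two continued fractions have a common tail exactly when $\beta\in GL_2(\Z)\alpha$ \cite[Theorem 175]{HW}. One might expect this to hold for every non-disjoint pair. That is false, and we find the exact threshold.

\begin{corollary}\label{c2}
Let $r\in\{1,2,\dots,\infty\}$. The following properties of $\alpha$ are equivalent.
\begin{itemize}
\item[(a)] If a $C^r$ flow over $\alpha$ is not disjoint from a $C^r$ flow over $\beta$, then $\beta\in GL_2(\Z)\alpha$.
\item[(b)] $q_{n+1}=O(q_n^{\max(r,2)})$. For $r=\infty$ this means that $\alpha$ is Diophantine.
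\end{itemize}
If (b) fails, each linear flow over $\alpha$ is isomorphic to $C^r$ flows over continuum many pairwise inequivalent $\beta$.
\end{corollary}

In connection with a problem of Ratner \cite{R2}, it was shown in \cite{DK} that for Diophantine $\alpha$ two smooth time changes with equal integrals are cohomologous or disjoint. A small smooth change of the roof is produced by a smooth time change near the transversal. So part (a) below shows that the Diophantine condition there is optimal.

\begin{corollary}\label{c3}
Let $\alpha$ be Liouville.
\begin{itemize}
\item[(a)] For every $f$ there is $g$, with $g-f\in C^\infty(\T)$ arbitrarily small and of mean zero, such that the flows over $\alpha$ under $f$ and $g$ are isomorphic, but $f-g(\cdot+\gamma)$ is not a measurable coboundary for any $\gamma\in\T$.
\item[(b)] Isomorphism of $C^\infty$ flows over $\alpha$ is a Borel relation which is not classifiable by countable structures.
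\end{itemize}
\end{corollary}

Kanigowski and Solomko \cite{KS2} first showed that $|A_f|$ is an isomorphism invariant. For equal jumps, Sheng \cite{Sh} proved spectral disjointness when $f=g$, for every $\alpha$ and almost every $\beta$. For $\alpha$ of bounded type, mild mixing and minimal self-joinings were obtained by Fr\k{a}czek and Lema\'nczyk \cite{FL1,FL2}. Theorem \ref{main} resembles in form the classification of rank-one actions by their cutting and stacking parameters \cite{DV}, but our flows have infinite rank \cite{KS1}. Roofs with several jumps are not treated here.

The proof starts from Ratner's shearing argument \cite{R1}, developed for such flows in \cite{FL1,KLU,DK}. The freedom to choose the direction of time comes from \cite{FK,KS1}. We use shearing to show that a non-product joining preserves the whole configuration of singularities seen from a point, at every scale. The joining must then match Ostrowski digits, and its existence becomes a three-series problem for these digits. Proposition \ref{graph} adapts the classical argument for Chacon's map \cite{JRS}. Our examples are sums of coboundaries in the style of \cite{AK}.

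\textbf{Plan of the paper.} Section \ref{s2} contains notation and estimates on Birkhoff sums and digits. Section \ref{s3} gives the shearing criterion. Theorem \ref{main} is proved in Section \ref{s4}, and the corollaries in Section \ref{s5}.

\section{Definitions and notations}\label{s2}

\subsection{Special flows and joinings}

The reflection $x\mapsto-x$ changes the sign of $A_f$, shifts the index of $(q_n)$ and $(P_n)$ by one, and keeps the isomorphism class. So we assume $A:=A_f>0$ and $B:=A_g>0$. Then (i) says that $A=B$ and $k$ is even. We also move the origin so that the jump is at $-\alpha$. With $f^{(N)}$, $N\in\Z$, denoting Birkhoff sums,
\[
f(x)=\bar f+A\big(\{x+\alpha\}-\tfrac12\big)+f_0(x),\qquad \int_\T f_0=0,\qquad t_{n,b}=f^{(bq_n)}(0).
\]
Unique ergodicity gives $f^{(N)}=N\bar f+o(N)$ uniformly. Applied to the derivative of $f_0$, it gives
\begin{equation}\label{smooth}
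f_0^{(N)}(x+u)-f_0^{(N)}(x)=o(1+|Nu|)\quad\text{as }u\to0,\text{ uniformly in }x,N.
\end{equation}

The flow acts by $T_t[x,s]=[x,s+t]$ on the quotient $X$ of $(\T\setminus\Z\alpha)\times\R$ by $(x,s+f(x))\sim(x+\alpha,s)$. Since the orbit of the jump is removed, the flow is continuous. We write $\bx=(x,s)$ for the representative with $0\le s<f(x)$. The flow is free, it has a unique invariant probability, and it is weakly mixing \cite{vN}. The space $Y$ of $(S_t)$ is defined in the same way, and $z=(\bx,\by)$ is a point of $X\times Y$.

A \emph{joining} is a $(T_t\times S_t)$-invariant probability on $X\times Y$. The flows are \emph{disjoint} if the product measure is the only joining, or equivalently the only ergodic one. The letters $c,C$ denote positive constants independent of $n$. Only large $n$ will matter.

\subsection{Ostrowski digits}

Put
\[
\delta_n=q_n\alpha-p_n=(-1)^n\eta_n,\qquad h_n=q_n\bar f,\qquad w_n=\eta_n/\bar f,\qquad \theta_n=q_n\eta_n .
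\]
We use the standard facts $\frac12\le h_{n+1}w_n\le1$, $h_{n+2}\ge2h_n$, $w_{n+2}\le w_n/2$, and $\|j\alpha\|\ge\eta_n$ for $0<|j|<q_{n+1}$. We also use the Denjoy--Koksma inequality $f^{(q_n)}=h_n+O(1)$ and the identities
\begin{equation}\label{cf}
\frac1{\theta_n}=a_{n+1}+\frac{h_{n-1}}{h_n}+\frac{w_{n+1}}{w_n},\qquad
w_n=\sum_{m\ge n}\frac{(-1)^{m-n}h_n}{h_mh_{m+1}} .
\end{equation}

Every $x\in\T\setminus\Z\alpha$ has a unique Ostrowski expansion $x=\sum_{n\ge0}b_n\delta_n$ (see \cite{RS}). Here $0\le b_n\le a_{n+1}$, $b_0<a_1$, and $b_n=a_{n+1}$ forces $b_{n-1}=0$. Set
\[
x_n=\sum_{m\ge n}b_m\delta_m,\qquad \ell_n=\sum_{m<n}b_mq_m,\qquad\text{so that }x=x_n+\ell_n\alpha .
\]
Let $J_n$ be the open interval between $-\delta_n$ and $-\delta_{n-1}$. Let $I_n\subset J_n$ be the one between $-\delta_n$ and $-\delta_{n-1}-\delta_n$. Then $(x_n,\ell_n)$ is the unique representation of $x$ with
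\begin{equation}\label{tower}
(x_n,\ell_n)\in\big(I_n\times[0,q_n)\big)\cup\big(J_n\times[0,q_{n-1})\big).
\end{equation}
Two points of one rotation orbit have the same digits from some index on.

Let $\P$ be Lebesgue measure and $\cF_n=\sigma(b_0,\dots,b_{n-1})$. Given $\cF_n$, the point $x_n$ is uniform on $J_n$ if $b_{n-1}=0$, and on $I_n$ otherwise. Since $|I_n|=\eta_{n-1}$ and $|J_n|=\eta_{n-1}+\eta_n$,
\begin{equation}\label{prob}
\P(b_n=b\mid\cF_n)\le\frac2{a_{n+1}},\qquad
\P(b_n=b\mid\cF_n)\ge\frac1{a_{n+1}+2}\ \text{ if }b<a_{n+1}.
\end{equation}

Define $\tau_n(\bx)=s+f^{(\ell_n)}(x_n)$, so that $\bx=T_{\tau_n(\bx)}[x_n,0]$. For $u\in I_n$, the orbit segment from $[u,0]$ to $[u+\delta_n,0]$ is a \emph{passage}. It lasts $h_n+O(1)$. Along it $x_n=u$, and $\tau_n$ is the elapsed time.

For $0\le N\le q_n$ the function $f^{(N)}$ has no jump in $J_n$. Hence $\xi_n:=\tau_{n+1}-\tau_n=f^{(b_nq_n)}(x_{n+1})$ satisfies
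\begin{equation}\label{xi}
\xi_n(x)=t_{n,b_n}+Ab_nq_nx_{n+1}+R_n(x),\qquad R_n(x):=f_0^{(b_nq_n)}(x_{n+1})-f_0^{(b_nq_n)}(0).
\end{equation}
Writing $i\alpha=i(p_n+\delta_n)/q_n$ and summing over $1\le i\le q_n$, we get for $u\in J_n$
\begin{equation}\label{turn}
f^{(q_n)}(u)=h_n+A\Big(q_nu+\frac{(q_n+1)\delta_n-(-1)^n}2\Big)+f_0^{(q_n)}(u).
\end{equation}
Summing this over $u=0,\delta_n,\dots,(b-1)\delta_n$ gives
\begin{equation}\label{Q}
t_{n,b}=Q_n(b)+f_0^{(bq_n)}(0)+O(1/h_n),\qquad Q_n(b):=bh_n+(-1)^n\tfrac A2(\theta_nb^2-b).
\end{equation}

\subsection{Diophantine and probabilistic lemmas}

\begin{lemma}\label{fourier}
There is $(\epsilon_n)\in\ell^2$ such that $|f_0^{(q_{n+1})}|\le\epsilon_n$ and
\[
|f_0^{(N)}(u)-f_0^{(N)}(\tilde u)|\le\epsilon_n\big(|u-\tilde u|/\eta_n\big)^{1/4}
\quad\text{for }0\le N\le q_{n+1},\ |u-\tilde u|\le2\eta_n .
\]
\end{lemma}

\begin{proof}
Let $\mu_n(j)=\min(q_{n+1},\|j\alpha\|^{-1})$ and
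\[
\epsilon_n=C\sum_{j\ne0}|\hat f_0(j)|\,\mu_n(j)\min\big(|j|\eta_n,(|j|\eta_n)^{1/4}\big).
\]
Both bounds hold term by term in the Fourier series, because $|\sum_{m<N}e^{2\pi ijm\alpha}|\le\mu_n(j)$. For the first bound and $|j|<q_{n+1}$, use instead that this sum, with $N=q_{n+1}$, is at most $C|j|\eta_{n+1}/\|j\alpha\|\le C|j|\eta_n\mu_n(j)$.

Let $\lambda_m^2=\sum|j\hat f_0(j)|^2$, the sum being over $q_m\le|j|<q_{m+1}$. Then $(\lambda_m)\in\ell^2$. By Cauchy--Schwarz, $\epsilon_n\le C\sum_m\omega_{n,m}\lambda_m$, where
\[
\omega_{n,m}^2=\eta_n^2\sum_{0<|j|<q_{m+1}}\|j\alpha\|^{-2}\quad(m\le n),\qquad
\omega_{n,m}^2=\eta_n^{1/2}\sum_{|j|\ge q_m}\frac{\mu_n(j)^2}{|j|^{3/2}}\quad(m>n).
\]
Any $q_{m+1}$ consecutive multiples of $\alpha$ are $\eta_m$-separated. So the first quantity is at most $C(\eta_n/\eta_m)^2$. Also, $\mu_n^2$ has sum at most $Cq_{n+1}^2$ over any $q_{n+1}$ consecutive integers, so the second is at most $C(q_{n+1}/q_m)^{1/2}$. Thus $\omega_{n,m}\le C2^{-|n-m|/8}$, and Young's inequality gives $(\epsilon_n)\in\ell^2$.
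\end{proof}

\begin{lemma}\label{series}
Let $\zeta_n:\{0,\dots,a_{n+1}\}\to[-1,1]$.
\begin{itemize}
\item[(a)] $R_n\to0$ uniformly, and $\sum(R_n-\E R_n)$ converges in $L^2$.
\item[(b)] If $\sum_na_{n+1}^{-1}\sum_b\zeta_n(b)^2<\infty$, then $\sum(\zeta_n(b_n)-\E\zeta_n(b_n))$ converges in $L^2$.
\item[(c)] Let $v_n$ be the variance of $\zeta_n$ for the uniform measure on $\{1,\dots,a_{n+1}-1\}$, with $v_n=0$ if $a_{n+1}=1$. If $\sum(\zeta_n(b_n)-\gamma_n)$ converges in probability for some constants $\gamma_n$, then $\sum v_n<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(a), (b). Lemma \ref{fourier} gives $|R_n|\le\epsilon_n$. Let $\varphi_n$ be $R_n$ or $\zeta_n(b_n)$. It is a function of $x_n$. By Lemma \ref{fourier} or \eqref{prob}, there is $(\varepsilon_n)\in\ell^2$ with
\[
\E(\varphi_n^2\mid\cF_n)\le\varepsilon_n^2,\qquad
\|\varphi_n-\E(\varphi_n\mid\cF_{n+1+p})\|_2\le\varepsilon_n2^{-p/8}\quad(p\ge0).
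\]
Since $|I_m|\ge|J_m|/2$, conditioning a function of $x_m$ on $\cF_m$ at least halves its oscillation, and the result is a function of $b_{m-1}$. So $\E(\varphi_n\mid\cF_{n-p})$ has oscillation at most $2^{1-p}\varepsilon_n$.

With $M_m=\E(\cdot\mid\cF_{m+1})-\E(\cdot\mid\cF_m)$, we get $\|M_{n+p}\varphi_n\|_2\le C\varepsilon_n2^{-|p|/8}$ for all $p\ge-n$. For fixed $p$ these functions are orthogonal. Summing over $p$,
\[
\Big\|\sum_{N\le n\le N'}(\varphi_n-\E\varphi_n)\Big\|_2\le C\Big(\sum_{n\ge N}\varepsilon_n^2\Big)^{1/2}.
\]

(c) Condition on the sets $\{n:b_n=0\}$ and $\{n:b_n=a_{n+1}\}$. The other digits are then independent and uniform on $\{1,\dots,a_{n+1}-1\}$. A subsequence of the partial sums converges almost surely. Hence the product of the moduli of the conditional characteristic functions is positive near $0$. As the $\zeta_n$ are bounded, this gives $\sum v_n\mathbf 1_{\{0<b_n<a_{n+1}\}}<\infty$ almost surely.

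This sum is bounded on a set of measure $>7/8$. By \eqref{prob}, $\P(0<b_n<a_{n+1})\ge1/4$ when $a_{n+1}\ge2$. Integrating over that set gives $\sum v_n<\infty$.
\end{proof}

\section{Shearing criterion}\label{s3}

Put $H_u\bx=[x+u\bar f,s]$, and $H_v\by=[y+v\bar g,s']$ for $\by=(y,s')$. If $T_t\bx$ has base coordinate $x+N\alpha$, then
\begin{equation}\label{shear}
T_tH_u\bx=T_{-\sigma}H_uT_t\bx,\qquad \sigma=\sigma(\bx,u,t):=f^{(N)}(x+u\bar f)-f^{(N)}(x).
\end{equation}
The singularities seen from $x$ form the set
\[
\Lambda_x=\Big\{\Big(\frac{m-x-(j+1)\alpha}{\bar f},\ \big(j+\tfrac12\big)\bar f\Big):m,j\in\Z\Big\}.
\]
It misses both axes. It is a coset of the unimodular lattice $\Lambda$ which has the bases $(\bfe_{n-1},\bfe_n)$, where $\bfe_n=(-\delta_n/\bar f,h_n)$. Let $G_L(u,t)=(Lu,t/L)$. The entries of $G_{h_n}\bfe_{n-1}$ and $G_{h_n}\bfe_n$ are bounded by $1$, so the lattices $G_{h_n}\Lambda$ stay in a compact set.

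For $\bfe\in\Lambda$ let $\omega_\bfe(x)=\det(\bfe,\lambda)\bmod1$, with any $\lambda\in\Lambda_x$. This is additive in $\bfe$. It equals $qx+\text{const}$ if $\bfe$ has height $q\bar f$, so it is uniformly distributed if $q\ne0$.

Let $\cN_x(u,t)$ be $\operatorname{sgn}(ut)$ times the number of points of $\Lambda_x$ in the rectangle with opposite corners $0$ and $(u,t)$. By \eqref{smooth},
\[
\sigma(\bx,u,t)=A\big(uN\bar f-\cN_x(u,N\bar f)\big)+o(1+|uN|),\qquad N\bar f=t+o(t).
\]
Suppose that $L_n\to\infty$, $L_nu_n\to U$, and $\cN_{x^n}(u_n,L_nt)$ is bounded for each $t$ in an interval. Along a subsequence these counts converge to a monotone integer-valued function $\cN(t)$, and
\begin{equation}\label{limit}
\sigma(\bx^n,u_n,L_nt)\to A\big(Ut-\cN(t)\big)\quad\text{for almost every $t$ in the interval.}
\end{equation}

Now fix an ergodic joining $\rho$ which is not the product. Let $\cG$ be the invariant, full measure set of points whose forward empirical measures converge weakly to $\rho$. If $z$ and $(T_a\times S_b)z$ are both in $\cG$, then $\rho$ is invariant under $\mathrm{Id}\times S_{b-a}$. Since $S_t$ is ergodic for $t\ne0$, this forces $a=b$.

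From now on, compact sets are taken in $\cG\cap\{s>0,\ s'>0\}$, and distances are measured in coordinates. Passing to convergent subsequences, we obtain the following.

\begin{lemma}\label{sep}
Suppose that $(\bx^n,\by^n)$ and $(T_{\sigma_n}H_{u_n}\bx^n,S_{\sigma'_n}H_{v_n}\by^n)$ lie in a fixed compact set, that $u_n,v_n\to0$, and that $\sigma_n,\sigma'_n$ are bounded. Then $\sigma_n-\sigma'_n\to0$.
\end{lemma}

Fix compact sets $C_j$ with $\rho(C_j)\to1$. A compact set $K$ is \emph{uniform} if, for every $j$, the forward and backward frequencies of visits to $C_j$ converge to $\rho(C_j)$ uniformly on $K$. By Egorov's theorem there are uniform sets of measure arbitrarily close to $1$.

\begin{proposition}\label{crit}
Let $z^n=(\bx^n,\by^n)$ and $\tilde z^n$ lie in a fixed uniform set, with $n$ running through any infinite set. Assume that their distance tends to $0$, and write $\tilde z^n=(T_{o(1)}H_{u_n}\bx^n,S_{o(1)}H_{v_n}\by^n)$ with $u_n,v_n\to0$.
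\begin{itemize}
\item[(a)] Let $L_n\to\infty$. If $\sigma(\bx^n,u_n,L_nt)$ and $\sigma'(\by^n,v_n,L_nt)$ have finite limits for almost every $t$ in an interval, then the limits agree almost everywhere on it.
\item[(b)] If $u_n=O(1/h_n)$, then $Bv_n-Au_n=o(1/h_n)$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Fix $j$ and $R$. Consider the $t\in[-R,R]$ such that, for infinitely many $n$, the orbits of $z^n$ and $\tilde z^n$ are both in $C_j$ at time $L_nt$. They have relative measure at least $2\rho(C_j)-1$. For such $t$ the limits agree, by \eqref{shear} and Lemma \ref{sep}. Let $j\to\infty$.

(b) It suffices to prove the claim along a subsequence of any given subsequence. Let $L=\min(h_n,1/|v_n|)$, and assume $Lu_n\to U$ and $Lv_n\to V$. The counts $\cN_{x^n}(u_n,t)$ are bounded for $|t|\le h_n$.

Suppose that one of the two counts $\cN'_{y^n}(v_n,\pm L/4)$ is bounded along a subsequence. Apply (a) and \eqref{limit} on $(0,\frac14)$ or on $(-\frac14,0)$. Comparing slopes gives $AU=BV$. If $L<h_n$ infinitely often, then $|V|=1$, so $U\ne0$ and $L\ge ch_n$. In either case the claim follows.

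Otherwise both counts are unbounded. The union of the two rectangles has area at most $\frac12$, so the points of $\Lambda'_{y^n}$ in it are collinear. By convexity they form an arithmetic progression, and the number of its terms on each side of the horizontal axis tends to infinity. Its vertical step $L'$ is $o(L)$, and $L'\to\infty$ because $v_n\to0$. At the scale $L'$, the limit \eqref{limit} is an unbounded function of $t\in\R$ for $(S_t)$, and a bounded one for $(T_t)$. This contradicts (a).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

In Subsections \ref{ss1}--\ref{ss3}, $\rho$ is an ergodic joining which is not the product. Once an even $k$ is given, we renumber the primed objects and the digits of $y$ so that index $n$ stands for $n+k$. This does not change the signs $(-1)^n$. We then put
\[
d_n=h_n-h'_n,\qquad D_n(z)=\tau'_n(\by)-\tau_n(\bx),\qquad \Delta_n=\Delta(P_n,P'_n).
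\]

\subsection{Joinings preserve the towers}\label{ss1}

\begin{proposition}\label{towers}
We have $A=B$, and there is an even $k$ such that, after renumbering, $h'_n/h_n\to1$, $w'_n/w_n\to1$, and $\rho$-almost surely
\begin{equation}\label{close}
x_n/\bar f-y_n/\bar g=o(1/h_n),\qquad D_n=o(h_n).
\end{equation}
\end{proposition}

Since $\tau_n=\ell_n\bar f+o(h_n)$, the second relation is equivalent to $\ell_n\bar f-\ell'_n\bar g=o(h_n)$.

\begin{proof}
\textbf{Nearby points.} Let $K$ be uniform. Call $z\in K$ a \emph{density point} if, for every neighbourhood $V$ of $z$, the set of $u$ such that $H_u\bx$ is the first coordinate of a point of $K\cap V$ has density $1$ at $0$. By Lebesgue's density theorem and a countable base, almost every $z\in K$ is a density point. For such $z$ and any $U\in\R$, there are $\tilde z^n\in K$ tending to $z$, with first coordinates $H_{u_n}\bx$ and $h_nu_n\to U$. By Proposition \ref{crit}(b), the corresponding $v_n$ satisfy $h_nv_n\to AU/B$.

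\textbf{The lattices $G_{h_n}\Lambda'$ stay in a compact set.} Otherwise, along a subsequence, there are nonzero $\bfe\in\Lambda'$ with $G_{h_n}\bfe\to0$. They are not horizontal. If $G_{h_n}\Lambda'_y$ meets a fixed ball, then $\|\omega_\bfe(y)\|\le C|G_{h_n}\bfe|$, an event whose probability tends to $0$. So along a further subsequence, for almost every $y$, each ball is eventually disjoint from $G_{h_n}\Lambda'_y$.

Take a density point with such a $y$, and $U=3$. The limit \eqref{limit} for $(S_t)$ is $3At$. But $G_{h_n}\Lambda_x$ meets $(0,3)^2$, so $\cN(t)\ge1$ for $t>3$. This contradicts Proposition \ref{crit}(a).

\textbf{The two configurations have the same limits.} Let $z$ be a density point. Pass to a subsequence along which, for each open quadrant $Q$, the counting measures of $G_{h_n}\Lambda_x\cap Q$ and $G_{h_n}\Lambda'_y\cap Q$ converge vaguely to measures $\mu_Q$ and $\mu'_Q$ on $\overline Q$. Let $\mathrm{Rect}(U,t)$ be the closed rectangle with opposite corners $0$ and $(U,t)$. Proposition \ref{crit}(a) and \eqref{limit} give
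\[
A\,\mu_Q\big(\mathrm{Rect}(U,t)\big)=B\,\mu'_Q\big(\mathrm{Rect}(AU/B,t)\big)\quad\text{for almost every }(U,t)\in Q .
\]
So $A\mu_Q$ is the image of $B\mu'_Q$ under a horizontal dilation by $B/A$. Both $\sum_Q\mu_Q$ and $\sum_Q\mu'_Q$ are counting measures of cosets of lattices, with atoms of mass $1$. Hence $A=B$ and $\mu_Q=\mu'_Q$.

The subsequence was taken inside an arbitrary one, so we have proved the following for almost every $z$.
\begin{itemize}
\item[$(*)$] In any fixed ball, each point of $G_{h_n}\Lambda_x$ is within $o(1)$ of a point of $G_{h_n}\Lambda'_y$. For large $n$ these two points lie in the same quadrant.
\end{itemize}
In particular there are homomorphisms $\iota_n:\Lambda\to\Lambda'$, independent of $z$, such that $G_{h_n}(\iota_n\bfe-\bfe)\to0$ for $\bfe=\bfe_{n-1},\bfe_n$. For large $n$ they preserve determinants, since these are integers.

\textbf{Identification of convergents.} By $(*)$ at the levels $n$ and $n+1$, both $\omega_{\iota_n\bfe_n}(y)$ and $\omega_{\iota_{n+1}\bfe_n}(y)$ equal $\omega_{\bfe_n}(x)+o(1)$ almost surely. So their difference is not uniformly distributed for large $n$, and $\iota_n\bfe_n-\iota_{n+1}\bfe_n$ is horizontal. Its horizontal coordinate tends to $0$, so it vanishes for large $n$.

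Put $\bfe_n^*=\iota_n\bfe_n=\iota_{n+1}\bfe_n$. Level $n$ shows that its height is $(1+o(1))h_n$. Level $n+1$ shows that its horizontal coordinate is $(1+o(1))(-1)^{n+1}w_n$.

The pairs $(\bfe^*_{n-1},\bfe^*_n)$ are bases of $\Lambda'$ with alternating determinants. Thus $\bfe^*_{n+1}=a^*\bfe^*_n+\bfe^*_{n-1}$ with $a^*\in\Z$, and $a^*\ge1$ because $h_{n+1}\ge2h_{n-1}$. So the heights increase, while the horizontal coordinates alternate in sign and decrease in modulus. A basis with these properties corresponds to two consecutive convergents of $\beta$ \cite[Theorem 172]{HW}. Hence $\bfe^*_n=\bfe'_{n+k}$ for a fixed $k$, which is even by the signs. We renumber.

\textbf{Base points.} Consider the point
\[
\lambda=\big(-x_n/\bar f,\ -(\ell_n+\tfrac12)\bar f\big)\in\Lambda_x .
\]
Each inequality in \eqref{tower} says on which side of an axis one of $\lambda$, $\lambda+\bfe_{n-1}$, $\lambda+\bfe_n$, $\lambda+\bfe_{n-1}+\bfe_n$ lies. So the quadrants of these four points characterize $\lambda$, by a rule depending only on the parity of $n$. By $(*)$, the point of $\Lambda'_y$ paired with $\lambda$ satisfies the same rule. It is therefore $(-y_n/\bar g,-(\ell'_n+\frac12)\bar g)$. This gives \eqref{close}.
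\end{proof}

\subsection{Joinings are graphs}\label{ss2}

\begin{lemma}\label{floor}
Let $z^n,\tilde z^n$ be sequences which satisfy \eqref{close} at level $n$, and whose first coordinates have the same $\ell_n$ and the same $s$. Then $E_n:=D_n(\tilde z^n)-D_n(z^n)$ tends to $0$ in each of the following cases:
\begin{itemize}
\item[(a)] the points lie in a fixed compact set, and $E_n$ is bounded;
\item[(b)] the points lie in a fixed uniform set, and their distance tends to $0$.
\end{itemize}
\end{lemma}

\begin{proof}
We omit the superscripts. Put $u=(\tilde x_n-x_n)/\bar f$ and $v=(\tilde y_n-y_n)/\bar g$. Then $\tilde\bx=H_u\bx$, $u=O(1/h_n)$ and $v=u+o(1/h_n)$. There are no jumps in $J_n$ and $J'_n$, so by \eqref{smooth}
\[
\tau_n(\tilde\bx)=\tau_n(\bx)+A\ell_n\bar fu+o(1),\qquad
H_v\by=S_{\tau'_n(\by)+A\ell'_n\bar gv+o(1)}[\tilde y_n,0].
\]
Since $\ell_n\bar fu-\ell'_n\bar gv\to0$, we get $\tilde\by=S_{E_n+o(1)}H_v\by$. Now (a) follows from Lemma \ref{sep}.

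In case (b), Proposition \ref{crit}(b) gives $\tilde y-y=v\bar g+o(1/h_n)$. Hence $\|(\tilde\ell'_n-\ell'_n)\beta\|=o(1/h_n)$, which forces $\tilde\ell'_n=\ell'_n$. So $\tilde\by$ and $H_v\by$ have the same base coordinate, and $\tilde\by=S_{o(1)}H_v\by$. Thus $E_n\to0$.
\end{proof}

Call a point of a passage \emph{central} if $q_n/3\le\ell_n\le2q_n/3$ and $s<\inf f$. Let $\kappa=\inf f/(10\bar f)$. Central points fill more than $3\kappa h_n$ units of time. This gives the following fact.
\begin{itemize}
\item[$(**)$] Suppose that two orbit segments in $X\times Y$ project to passages of $(T_t)$, and each spends time at most $\kappa h_n$ outside a set $C$. Then they contain points of $C$ whose first coordinates are central and have the same $\ell_n$ and $s$.
\end{itemize}
If $\by$ runs through a passage whose starting time is within $o(h_n)$ of that of $\bx$, then $y_n$ and $D_n$ are constant over the central points.

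\begin{proposition}\label{graph}
If the two flows coincide, $\rho$ is the graph of some $T_t$. In general, $\rho$ is the graph of an isomorphism, and any two isomorphisms differ by a time shift.
\end{proposition}

\begin{proof}
\textbf{Self-joinings.} Here $k=0$. If $\bx$ and $\by$ lie on one orbit with positive probability, then $\rho$ is the graph of some $T_t$, by ergodicity. Otherwise a typical $z$ has $b_n\ne b'_n$ for infinitely many $n$. We consider only these $n$ and derive a contradiction.

Put $u=y_n-x_n$. By \eqref{close}, $u=(b'_n-b_n)\delta_n+o(\eta_n)$ and $q_nu\to0$. So $|u|\ge\eta_n/2$, $a_{n+1}\to\infty$, and
\[
M:=\lfloor1/(20q_n|u|)\rfloor\to\infty,\qquad 3M\eta_n\le(0.3+o(1))|I_n| .
\]
Choose the sign $\pm$ which moves $x_n$ towards the farther end of $I_n$. Then $x_n\pm i\delta_n$ and $y_n\pm i\delta_n$ lie in $I_n$ for $1\le i\le3M$. They are the starting points of the next, or previous, $3M$ passages of $\bx$ and $\by$. By \eqref{smooth}, at the central points of the $i$-th passage the value of $D_n$ is
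\[
D_n(z)-\big(f^{(\pm iq_n)}(y_n)-f^{(\pm iq_n)}(x_n)\big)=D_n(z)\mp Aiq_nu+o(1).
\]

Take a compact $C$ with $\rho(C)>1-\kappa/10$. By the ergodic theorem, some passage with $i\le M$ and some passage with $2M\le i\le3M$ each spend time at most $\kappa h_n$ outside $C$. Apply $(**)$ to them. We get points as in Lemma \ref{floor}(a), with $A/20-o(1)\le|E_n|\le3A/20+o(1)$. This is a contradiction.

\textbf{General joinings.} Let $\by,\tilde\by$ be conditionally independent given $\bx$, with both pairs $(\bx,\by)$ and $(\bx,\tilde\by)$ distributed by $\rho$. By \eqref{close}, $q'_n(y_n-\tilde y_n)\to0$ almost surely. The product measure does not have this property. So almost every ergodic component of the law of $(\by,\tilde\by)$ is a non-product self-joining. By the first part, $\tilde\by=S_t\by$ for some $t$. Both pairs lie in $\cG$, so $t=0$.

Thus $\by$ is a function of $\bx$, and by symmetry $\bx$ is a function of $\by$. Two isomorphisms differ by an automorphism of $(T_t)$, which is a time shift by the first part.
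\end{proof}

\begin{proposition}\label{offset}
There are constants $s_n$ such that $D_n-s_n\to0$ almost surely.
\end{proposition}

\begin{proof}
Take a uniform set $C$ with $\rho(C)>1-\kappa/10$, contained in the graph, on which \eqref{close} holds uniformly. Take a second such set $K$, of measure close to $1$, on which the forward and backward frequencies of visits to $C$ also converge uniformly. The isomorphism is uniformly continuous on the projections of these compact sets.

Let $z$ be a density point of $K$. Moving horizontally, we find $z^n\in K$ tending to $z$, with the same $\ell_n$ and $s$, and with $x_n$ in the middle third of $I_n$. By Lemma \ref{floor}(b), $D_n(z^n)-D_n(z)\to0$. By \eqref{close}, the point $z^n$ has $y_n\in I'_n$ for large $n$. Its passage spends time at most $\kappa h_n$ outside $C$.

Do the same for a second density point $\tilde z$, and apply $(**)$. We get two points of $C$ at which $D_n$ equals $D_n(z^n)$ and $D_n(\tilde z^n)$. Their first coordinates are at distance $o(1)$, hence so are their second coordinates. Lemma \ref{floor}(b) now gives $D_n(z)-D_n(\tilde z)\to0$.

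So this holds for almost every pair $(z,\tilde z)$. Put $s_n=D_n(\tilde z)$ for one typical $\tilde z$.
\end{proof}

\subsection{Necessity of the conditions}\label{ss3}

We first set up notation that will also be used for sufficiency. Assume $A=B$, $k$ even and $h'_n/h_n\to1$. At level $n$ write $a=a_{n+1}$ and $a'=a'_{n+1}$. Since $a=(h_{n+1}-h_{n-1})/h_n$, we have $a'/a\to1$. The level is \emph{regular} if $a=a'$. Along irregular levels $a\to\infty$. The recurrences for $h_n$ and $h'_n$ give
\begin{equation}\label{rec}
d_{n+1}=ad_n+d_{n-1}+(a-a')h'_n .
\end{equation}
If $(d_n)$ is bounded, then \eqref{cf} gives
\begin{equation}\label{theta}
w'_n/w_n=1+O(1/h_n),\qquad 1/\theta'_n-1/\theta_n=a'-a+O(1/h_n).
\end{equation}
If $(d_n)$ is summable, then \eqref{turn}, \eqref{theta} and Lemma \ref{fourier} give $(\chi_n)\in\ell^2$ such that at regular levels
\begin{equation}\label{nbr}
\big|(t'_{n,b+1}-t'_{n,b})-(t_{n,b+1}-t_{n,b})\big|\le\chi_n\qquad(0\le b<a).
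\end{equation}

Given constants $c_n$, call the digits $b\in[0,a]$ and $b'\in[0,a']$ \emph{matched} if $|t'_{n,b'}-t_{n,b}-c_n|<1$. The gaps of $P_n$ are $h_n+O(1)$ and those of $P'_n$ are $h'_n+O(1)$. So for large $n$, matching is an increasing partial bijection. Let $U_n$ be the total number of unmatched digits on both sides. Matched digits satisfy $|b-b'|\le U_n$. Put $\zeta_n(b)=t'_{n,b'}-t_{n,b}-c_n$ if $b$ is matched with $b'$, and $\zeta_n(b)=0$ if $b$ is unmatched.

\begin{lemma}\label{incr}
Suppose that $(d_n)$ is bounded and $\sum U_n/a_{n+1}<\infty$. If the digits of $x$ and $y$ are matched for all large $n$, then
\[
\xi'_n(y)-\xi_n(x)=c_n+\zeta_n(b_n)+R'_n(y)-R_n(x)+r_n,\qquad \sum|r_n|<\infty .
\]
\end{lemma}

\begin{proof}
Let $\varrho_n=U_n/a_{n+1}+1/h_n$, a summable sequence. By \eqref{theta},
\[
|b_nh_n-b'_nh'_n|\le C\varrho_nh_{n+1},\qquad |b_nw_n-b'_nw'_n|\le C\varrho_n/h_n .
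\]
Now $b_nq_nx_{n+1}=b_nh_n\sum_{m>n}(-1)^mb_mw_m$, and similarly for $y$. So \eqref{xi} gives, for large $n$,
\[
|r_n|\le C\varrho_n+C\sum_{m>n}\varrho_m\,h_{n+1}/h_m .
\]
This is summable because $h_m$ grows geometrically.
\end{proof}

\begin{proof}[Proof that non-disjoint flows satisfy (i)--(iii)]
Proposition \ref{towers} gives $k$ and (i). Put $c_n=s_{n+1}-s_n$, with $s_n$ from Proposition \ref{offset}. Then
\[
\xi'_n(y)-\xi_n(x)-c_n=D_{n+1}-D_n-c_n\to0\quad\text{almost surely.}
\]
By \eqref{close} at the levels $n$ and $n+1$, the difference of the linear terms in \eqref{xi} tends to $0$. Also $R_n,R'_n\to0$. Hence $t'_{n,b'_n}-t_{n,b_n}-c_n\to0$ almost surely.

Let $V_n$ count the digits $b<a$ with $\dist(t_{n,b}+c_n,P'_n)\ge\frac12$, together with the digits $b'<a'$ with $\dist(t'_{n,b'}-c_n,P_n)\ge\frac12$. Almost surely such digits occur only finitely often. By \eqref{prob} and the conditional Borel--Cantelli lemma,
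\begin{equation}\label{V}
\sum V_n/a_{n+1}<\infty,\qquad\text{and clearly }\ U_n\le V_n+2 .
\end{equation}

\textbf{Proof of (ii).} Suppose first that there are finitely many irregular levels. By \eqref{rec}, $d_n$ is eventually a fixed linear combination of $q_n$ and $\delta_n$. Since $d_n=o(h_n)$, we get $d_n=O(\eta_n)$, and (ii) holds.

Suppose now that there are infinitely many. Let $m<m'$ be consecutive irregular levels. Between them \eqref{rec} is homogeneous. A solution vanishing at one endpoint at least doubles in modulus every two steps away from that endpoint. Hence
\begin{equation}\label{dich}
|d_n|\le C\big(2^{-(n-m)/2}|d_m|+2^{-(m'-n)/2}|d_{m'}|\big)\qquad(m\le n\le m').
\end{equation}
At a large irregular level $U_n=o(a)$, so two consecutive digits $b,b+1$ are matched, say with $b',b'+j$. Then $h_n+O(1)=j(h'_n+O(1))$, so $j=1$ and $d_n=O(1)$. By \eqref{dich}, the whole sequence $(d_n)$ is bounded.

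We claim that at irregular levels
\begin{equation}\label{count}
U_n\ge c\,|a-a'|\,h_n .
\end{equation}
Identify the digit $0$ with $a$, and on the other side $0$ with $a'$. The matched pairs cut these two cycles into corresponding arcs, of lengths $m_i$ and $m'_i$, with $\sum m_i=a$ and $\sum m'_i=a'$. Corresponding arcs take the same time up to $O(1)$. For the arc which closes the cycle this holds because $t_{n,a}=h_{n+1}-h_{n-1}+O(1)=t'_{n,a'}+O(1)$.

All gaps are $h_n+O(1)$, so $|m_i-m'_i|h_n\le C(m_i+m'_i)$. The two arcs contain at least $m_i+m'_i-2$ unmatched digits. This number is therefore at least $c|m_i-m'_i|h_n$. Summing over $i$ proves \eqref{count}.

By \eqref{rec}, \eqref{count} and \eqref{V}, at large irregular levels
\[
|d_n|\le C|a-a'|h_n/a\le CV_n/a .
\]
This is summable. Together with \eqref{dich} it proves (ii).

\textbf{Proof of (iii).} Suppose that $n$ is large and $V_n=0$. By \eqref{count} the level is regular. Each $b<a$ is then matched with $b'=b$, with error less than $\frac12$. By \eqref{nbr} the digit $a$ is matched too, so $U_n=0$. Thus $U_n\le3V_n$ for all large $n$, and Lemma \ref{incr} applies.

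The series $\sum(\xi'_n-\xi_n-c_n)$ converges almost surely, by Proposition \ref{offset}. By Lemmas \ref{incr} and \ref{series}(a), $\sum(\zeta_n(b_n)-\gamma_n)$ converges in probability for suitable constants $\gamma_n$. Lemma \ref{series}(c) gives $\sum v_n<\infty$.

To bound $\Delta_n$, translate by $c_n$ plus the mean of $\zeta_n$ on $\{1,\dots,a-1\}$, or by $c_n+\zeta_n(0)$ if $a=1$. If $U_n\ge1$, the unmatched digits and the digits $0,a$ contribute at most $3U_n/a$. If $U_n=0$, the digits $0,a$ are compared with their neighbours by \eqref{nbr}. In both cases
\[
\Delta_n\le C\big(v_n+U_n/a+\chi_n^2\big),
\]
which is summable.
\end{proof}

\subsection{Sufficiency of the conditions}\label{ss4}

\begin{proof}[End of the proof of Theorem \ref{main}]
Assume (i)--(iii). Choose any $c_n$ for which the averages in the definition of $\Delta_n$ are summable. By \eqref{rec} and (ii), $\sum|a-a'|/a<\infty$. The numbers of unmatched digits on the two sides differ by $|a-a'|$. Hence
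\[
\sum_nU_n/a_{n+1}<\infty,\qquad \sum_na_{n+1}^{-1}\sum_b\zeta_n(b)^2<\infty .
\]

\textbf{Definition of the map on digits.} If $U_n=0$, then $a=a'$ and each $b$ is matched with $b'=b$. In this case call all digits \emph{good}. If $U_n\ge1$, call $b$ good if it is matched with some $b'$, and $0<b<a$ and $0<b'<a'$. At most $5U_n$ digits are not good. By \eqref{prob}, almost every $x$ has good digits from some large index $N$ on.

For such $x$, let $y$ have the matched digits $b'_n$ for $n\ge N$, and zeros before. This sequence is admissible. Indeed, suppose $b'_n=a'_{n+1}$ with $n>N$. Then $U_n=0$ and $b_n=a_{n+1}$, so $b_{n-1}=0$. As this digit is good, $U_{n-1}=0$ and $b'_{n-1}=0$.

Fix $N$. The preimage under $x\mapsto y$ of an atom of $\cF'_n$ is contained in at most $q_N$ atoms of $\cF_n$. Atoms of $\cF_n$ and $\cF'_n$ have comparable measures. So preimages of null sets are null.

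\textbf{Definition of the isomorphism.} By Lemma \ref{series}(a),(b), the centred series formed from $\zeta_n(b_n)$, $R_n(x)$ and $R'_n(y)$ converge almost everywhere along a common subsequence of partial sums. By Lemma \ref{incr} there are constants $s_n$ such that
\[
s_n-\sum_{N\le m<n}\big(\xi'_m(y)-\xi_m(x)\big)
\]
converges along this subsequence for almost every $x$. Since $[y_N,0]=S_{\xi'_N+\dots+\xi'_{n-1}}[y_n,0]$, the limit
\[
\Phi(\bx)=\lim S_{\tau_n(\bx)+s_n}[y_n,0]
\]
exists along the subsequence. It lies on the orbit of $[y_N,0]$ and does not depend on $N$.

For large $n$, the points $\bx$ and $T_t\bx$ have the same $x_n$, and $\tau_n(T_t\bx)=\tau_n(\bx)+t$. So $\Phi$ is defined on an invariant set of full measure, and $\Phi T_t=S_t\Phi$. By unique ergodicity, $\Phi$ preserves the measures. Its graph carries an ergodic non-product joining, so $\Phi$ is an isomorphism by Proposition \ref{graph}.

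Together with Proposition \ref{graph} and Subsection \ref{ss3}, this proves the theorem.
\end{proof}

\section{Proofs of the corollaries}\label{s5}

If $(d_n)$ is bounded and the level is regular, then \eqref{rec} and \eqref{theta} give
\begin{equation}\label{reg}
\max_{0\le b\le a}|Q'_n(b)-Q_n(b)|\le|d_{n-1}|+|d_{n+1}|+C/h_n .
\end{equation}

\begin{proof}[Proof of Corollary \ref{c1}]
The second case reduces to the first. Both non-disjointness and the arithmetic condition imply $q'_{n+k}\asymp q_n$. So we may assume that $\|j\alpha\|,\|j\beta\|\ge c|j|^{-r}$ for $j\ne0$. Then $f_0$ and $g_0$ are $L^2$ coboundaries, by their Fourier series. They can be replaced by nearby trigonometric polynomials of mean zero without changing the isomorphism classes.

In the first case $f_0$ is the coboundary of a Lipschitz function. So \eqref{Q} reads $t_{n,b}=Q_n(b)+O(1/h_n)$, and likewise for $g$. The arithmetic condition gives $d_n=O(\eta_n)$, and then (iii) follows from \eqref{reg}.

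Conversely, assume (i)--(iii), and let $c_n$ realize the minimum in $\Delta_n$. Suppose that there are infinitely many irregular levels, and let $n$ run through them. Then $a\to\infty$ and $U_n=o(a)$. For integers $|j|\le U_n$ put
\[
\phi_j(b)=Q'_n(b+j)-Q_n(b)-c_n,\qquad\text{for real }b\in[0,a]\text{ with }b+j\in[0,a'] .
\]
By \eqref{theta}, $\phi_j$ is a quadratic polynomial with slope $o(1)$ on its domain and second derivative at least $c/a^2$ in modulus. So its oscillation is at least $c$.

The sets $\{|\phi_j|\le1\}$ are pairwise disjoint, because $Q'_n$ has slope $h_n+O(1)$. On each component $I$ of such a set, $\sup_I|\phi_j|\ge c$. Indeed, either the value $1$ is attained or $I$ is the whole domain. The elementary sublevel estimate for quadratic polynomials then gives
\begin{equation}\label{remez}
|\{b\in I:|\phi_j(b)|\le2\epsilon\}|\le C\sqrt\epsilon\,|I| .
\end{equation}
So $\bigcup_j\{|\phi_j|\le2\epsilon\}$ has measure at most $C\sqrt\epsilon\,a$.

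On the other hand, $\Delta_n\to0$. So all but $o(a)$ integers $b\in[0,a]$ satisfy $|\phi_j(b)|\le\epsilon$ for some $j$. Since the slopes are $o(1)$, the union above has measure $a-o(a)$. For small $\epsilon$ this is a contradiction. Hence $a_n=a'_n$ for all large $n$.
\end{proof}

The examples use the following perturbations.

\begin{lemma}\label{pert}
Let $n_1<n_2<\dots$ and $\Gamma_i\in C^\infty(\T)$. Put $\psi_i(x)=\Gamma_i((-1)^{n_i}q_{n_i}x)$ and $g_i=\psi_i(\cdot+\alpha)-\psi_i$. Then
\[
\|g_i\|_{C^s}\le C_s\|\Gamma_i\|_{C^{s+1}}\,q_{n_i}^s/q_{n_i+1}.
\]
Suppose that these bounds are summable for $s=1$, and let $g_*=\sum g_i$. Then there is $(\nu_n)\in\ell^1$ such that, for $0\le b\le a_{n+1}$,
\[
g_*^{(bq_n)}(0)=
\begin{cases}\Gamma_i(b\theta_n)-\Gamma_i(0)+O(\nu_n)&\text{if }n=n_i,\\ O(\nu_n)&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
The first bound holds because $g_i(x)=\Gamma_i(\vartheta+\eta_{n_i})-\Gamma_i(\vartheta)$, where $\vartheta=(-1)^{n_i}q_{n_i}x$. Next, $g_i^{(bq_n)}(0)=\psi_i(b\delta_n)-\psi_i(0)$, which is the stated main term when $n=n_i$. For $n<n_i$ its modulus is at most $q_{n+1}\|g_i\|_\infty$. For $n>n_i$ it is at most $\|\Gamma_i\|_{C^1}q_{n_i}\eta_{n-1}$. The sum of these bounds over $n\ne n_i$ is at most $C\|\Gamma_i\|_{C^1}q_{n_i}/q_{n_i+1}$.
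\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
For $r\ge2$, (b) implies (a) by Corollary \ref{c1}. For $r=1$, (b) gives $a_{n+1}=O(h_n)$. Then (ii) and \eqref{rec} give $a-a'\to0$, so (a) holds.

Suppose that (b) fails. We may assume $r\ge2$. Choose levels $n_i$ such that
\begin{equation}\label{levels}
\sum_i2^{i(s+1)}q_{n_i}^s/q_{n_i+1}<\infty\quad\text{for every finite }s\le r .
\end{equation}
Let $f$ be linear. Define $\beta$ by $a'_{n+1}=a_{n+1}+1$ for $n\in\{n_i\}$, and $a'_{n+1}=a_{n+1}$ otherwise. Then $1\le q'_n/q_n\le\prod_i(1+1/a_{n_i+1})<\infty$.

\textbf{Definition of $\bar g$.} The numbers $W_n=q'_{n+1}q_n-q'_nq_{n+1}$ satisfy $W_n=-W_{n-1}+(a'-a)q_nq'_n$. So $|W_n|\le C\sum_{n_i\le n}q_{n_i}^2$. The increments of $q'_n/q_n$ are $W_n/(q_nq_{n+1})$, so this ratio converges. Put $\bar g=\bar f\lim q_n/q'_n$. Then
\[
\sum_n|d_n|\le C\sum_nq_n\sum_{m\ge n}\frac{|W_m|}{q_mq_{m+1}}
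\le C\sum_m\frac{|W_m|}{q_{m+1}}\le C\sum_i\frac{q_{n_i}^2}{q_{n_i+1}}<\infty .
\]

\textbf{Definition of $g$.} Let $n=n_i$. By \eqref{rec}, $d_n=O(h_n/a)$. Choose an integer $j=O(h_n)$ with $|d_n-(-1)^nAj\theta_n|\le A\theta_n$, and put
\[
F(\vartheta)=Q_n(\vartheta/\theta'_n-j)-Q'_n(\vartheta/\theta'_n).
\]
The derivative of $F$ is
\[
\frac{d_n-(-1)^nAj\theta_n}{\theta'_n}+(-1)^nA\,\frac{\theta_n-\theta'_n}{(\theta'_n)^2}\,\vartheta .
\]
Both coefficients are bounded, by the choice of $j$ and \eqref{theta}. Multiplying by a cut-off, we get $\Gamma_i\in C^\infty(\T)$ which vanishes at $0$, equals $F-F(0)$ on $[2^{-i},1-2^{-i}]$, and satisfies $\|\Gamma_i\|_{C^s}\le C_s2^{is}$.

Let $g$ have jump $A$, mean $\bar g$ and smooth part $g_0=g_*$, where $g_*$ is given by Lemma \ref{pert} for the rotation $\beta$. By \eqref{levels}, $g_0\in C^r$. If enough initial levels were discarded from $(n_i)$, then $\inf g>0$.

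\textbf{Verification of (iii).} At regular levels, use \eqref{Q}, \eqref{reg} and Lemma \ref{pert}. At $n=n_i$ we have
\[
t'_{n,b+j}=t_{n,b}-F(0)+O(\nu_n+1/h_n)
\]
for all digits $b$ except a proportion $O(2^{-i}+h_n/a)$. These proportions are summable by \eqref{levels}. So the flows are isomorphic.

The construction applies to every subset of $\{n_i\}$, and distinct subsets give distinct $\beta$. Since $GL_2(\Z)$-orbits are countable, we obtain continuum many inequivalent $\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Choose levels satisfying \eqref{levels} with $r=\infty$. Discarding initial levels makes the perturbations below as small as we wish.

(a) For $n=n_i$ choose $\Gamma_i$ with $\|\Gamma_i\|_{C^s}\le C_s2^{is}h_n$ and
\[
\Gamma_i=0\ \text{ on }[0,\tfrac12],\qquad
\Gamma_i(\vartheta)=-h_n-(-1)^nA(\vartheta-\tfrac12)\ \text{ on }[\tfrac12+2^{-i},1-2^{-i}].
\]
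Let $g=f+g_*$. By Lemma \ref{pert}, $t'_{n,b}=t_{n,b}+O(\nu_n)$ if $n\notin\{n_i\}$, and also if $n=n_i$ and $b\theta_n\le\frac12$. If $n=n_i$ and $(b+1)\theta_n$ lies in the second interval, then by \eqref{turn}
\[
t'_{n,b+1}=t_{n,b}+O(\theta_n+\epsilon_{n-1}+\nu_n).
\]
So Subsection \ref{ss4} applies with $c_n=0$. It gives an isomorphism $\Phi$ for which $b'_{n_i}-b_{n_i}$ equals $0$ or $1$, each with Lebesgue probability tending to $\frac12$.

Suppose that $f-g(\cdot+\gamma)=\psi(\cdot+\alpha)-\psi$ with $\psi$ measurable. Then $[x,s]\mapsto[x+\gamma,s+\psi(x)]$ is an isomorphism. By uniqueness, $y-x\in\gamma+\Z\alpha$ almost everywhere on the graph of $\Phi$. For two typical points $z,\tilde z$ of this graph, \eqref{close} shows that
\[
(y_n-x_n)-(\tilde y_n-\tilde x_n)=j_n\alpha\bmod1,\qquad j_n=o(q_n),\qquad \|j_n\alpha\|=o(1/q_n).
\]
Hence $j_n=0$ for large $n$, and so $b'_n-b_n=\tilde b'_n-\tilde b_n$ for all large $n$. But for independent points this equality fails at $n=n_i$ with probability tending to $\frac12$. This is a contradiction.

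(b) Conditions (i)--(iii) are Borel in $(f,g)$. Fix a linear $f$. For $\omega\in\{0,1\}^\N$ let $f_\omega=f+g_*$, where
\[
\Gamma_i(\vartheta)=\omega_i\,i^{-1/2}\cos2\pi\vartheta .
\]
The map $\omega\mapsto f_\omega-f\in C^\infty(\T)$ is continuous. We claim that the flows under $f_\omega$ and $f_{\omega'}$ are isomorphic if and only if
\begin{equation}\label{E2}
\sum_{i:\ \omega_i\ne\omega'_i}1/i<\infty .
\end{equation}
If \eqref{E2} holds, then (iii) follows from Lemma \ref{pert}, with $c_n=0$.

Conversely, suppose that the flows are isomorphic. Then $k=0$. At $n=n_i$ define $\phi_j$ as in the proof of Corollary \ref{c1}, adding to each $Q_n(b)$ the corresponding term $\Gamma_i(b\theta_n)-\Gamma_i(0)$. The slope of $\phi_j$ is $(-1)^nAj\theta_n+O(i^{-1/2}\theta_n)$. So for $j\ne0$ and large $i$, this slope is $o(1)$ and varies by a factor less than $2$, and $\phi_j$ has oscillation at least $c$. Hence \eqref{remez} holds for all $j\ne0$.

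The same covering argument shows that all but $o(a)$ digits are matched with $b'=b$. On such a set of digits, $\cos2\pi b\theta_n$ has variance bounded below. Therefore
\[
\Delta_{n_i}\ge c/i-C(\nu_{n_i}+1/h_{n_i})^2\qquad\text{whenever }\omega_i\ne\omega'_i\text{ and $i$ is large}.
\]
So (iii) implies \eqref{E2}, and the claim is proved.

The relation \eqref{E2} is the summable equivalence relation on $\{0,1\}^\N$. By Hjorth's turbulence theorem, it is not Borel reducible to isomorphism of countable structures \cite{Hj,Ka}. The same therefore holds for isomorphism of the flows.
\end{proof}

\end{document}
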